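\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\MAH}{MAH}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\def\C{\mathbb C}
\def\B{\mathbb B}
\def\P{\mathbb P}
\def\e{\varepsilon}

\begin{document}
\title{A Frostman criterion for H\"older continuous potentials in every bidegree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a positive closed $(p,p)$-current on a compact K\"ahler manifold $(X,\omega)$ has H\"older continuous super-potentials if and only if, on holomorphically embedded balls, its mass is dominated by a power of the mass of $\omega^p$. In top degree this describes the Monge-Amp\`ere measures of H\"older continuous $\omega$-plurisubharmonic functions. On projective space we deduce that H\"older continuity of a super-potential can be tested on algebraic cycles, one degree at a time. The proof rests on an incidence estimate for pairs of currents, obtained from a holomorphic form of polynomial partitioning.
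\end{abstract}
\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ and volume $1$. Denote by $\MAH(X,\omega)$ the set of measures $(\omega+dd^cu)^n$ with $u$ H\"older continuous and $\omega$-plurisubharmonic ($\omega$-psh). When $n=1$, a probability measure lies in this set exactly when it gives mass $O(r^a)$ to discs of radius $r$, for some $a>0$. Demailly, Dinew, Guedj, Hiep, Ko\l odziej and Zeriahi \cite{DDGHKZ} asked for a description in higher dimension. Round balls cannot provide one. The area measure of a hypersurface gives them mass $O(r^{2n-2})$ and has no bounded potential, whereas $(dd^c|z|^\alpha)^n$ gives mass comparable to $r^{n\alpha}$ to balls centred at $0$.

Sufficient conditions were found by Ko\l odziej \cite{K}, Hiep \cite{Hi} and Vu \cite{Vu}. For $L^p$ densities the exponent of \cite{DDGHKZ} has recently been made sharp \cite{HZ,JLZ}. The characterizations in \cite{DDGHKZ,DN,DKN} are functional: they test the measure against all quasi-psh functions, or against a Sobolev space. In particular, Dinh and Nguy\^en \cite{DN} showed that a probability measure is in $\MAH(X,\omega)$ if and only if it has H\"older continuous super-potentials.

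This makes the question a special case of a wider one. Super-potentials were introduced by Dinh and Sibony \cite{DS1,DS2} to replace potentials for positive closed $(p,p)$-currents, and their H\"older continuity is the basic regularity property in the intersection theory and dynamics of such currents. Its definition involves all positive closed currents of dimension $p-1$. For $p=1$ it amounts to a power decay of Lelong ratios. We know of no geometric characterization in the literature for $p>1$. The purpose of this paper is to give one for every $p$.

Let $\B_r\subset\C^n$ be the ball of radius $r$ about $0$, and put $\B=\B_1$ and $\beta=dd^c|z|^2$. A positive closed $(p,p)$-current $T$ on a complex $n$-manifold will be called a \emph{Frostman current} if each point has a coordinate neighbourhood $D$, with constants $C,a>0$, such that
\begin{equation}\label{F}
\int_{\B_{1/2}}\Phi^*T\wedge\beta^{n-p}\le C\Big(\int_{\B}\Phi^*\beta^p\wedge\beta^{n-p}\Big)^a
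\end{equation}
for all injective holomorphic maps $\Phi:\B\to D$.

\medskip
\noindent{\bf Theorem A.} {\it Let $1\le p\le n$. A positive closed $(p,p)$-current on $X$ has H\"older continuous super-potentials if and only if it is a Frostman current.}
\medskip

In top degree we recover the one-dimensional statement, with discs replaced by holomorphic images of the ball.

\medskip
\noindent{\bf Theorem B.} {\it A probability measure $\mu$ is in $\MAH(X,\omega)$ if and only if each point has a neighbourhood $D$, with constants $C,a>0$, such that
$$\mu\big(\Phi(\B_{1/2})\big)\le C\,\Vol\big(\Phi(\B)\big)^a$$
for all injective holomorphic maps $\Phi:\B\to D$.}
\medskip

The convexity and the $L^p$-property of $\MAH(X,\omega)$ proved in \cite{DDGHKZ} can be read off from these inequalities, as can the H\"older case of the domination principle of \cite{DNV}. Nonlinear maps are needed: the area measure on a bounded piece of the parabola $\{z_2=z_1^2\}\subset\C^2$ passes the test for all affine $\Phi$.

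On $\P^n$ the criterion takes an algebraic form. Let $\omega$ be the Fubini-Study form and write a current of mass one as $T=\omega^p+dd^cW$. For a subvariety $V$ of pure dimension $p-1$, the expression
$$h_V(g)=\int_{gV}W,\qquad g\in G={\rm PGL}(n+1,\C),$$
defines a distribution on $G$ (see Section \ref{proj}). Fix a small ball $G_0\subset G$ about the identity.

\medskip
\noindent{\bf Theorem C.} {\it The current $T$ has H\"older continuous super-potentials if and only if there is $a>0$ with the following property: for each $d$, the $h_V$ with $\deg V\le d$ are $a$-H\"older functions on $G_0$, with seminorms bounded by some constant $C_d$.}
\medskip

Nothing is required of the growth of $C_d$. The theorem therefore does not reduce to approximating currents by cycles.

Our main estimate is local. As a by-product it extends the product of \cite{DS1,DS2} to manifolds which need not be compact or K\"ahler.

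\medskip
\noindent{\bf Theorem D.} {\it Let $T$ be a Frostman current on a complex manifold. The product $S\mapsto T\wedge S$, defined for smooth positive closed forms on open subsets, has a unique continuous extension to positive closed currents $S$ that is compatible with restriction. The current $T\wedge S$ is positive and closed. Locally, on sets of bounded mass, it is a H\"older continuous function of $S$ for the norm dual to $\mathcal C^2$.}
\medskip

The difficulty in Theorem A is to bound the amount of near-intersection between $T$ and an arbitrary current $R$ of dimension $p-1$, whose support may contain no analytic set. We treat this as an incidence problem, following the polynomial partitioning scheme of Guth and Katz \cite{GK} and the descent on dimension of Guth \cite{Gu}. Suppose first that the near-intersections avoid hypersurfaces of degree $m$. They can then be shared among about $m^n$ cells, while $T$ and $R$ contribute only $m^{n-p}$ and $m^{p-1}$ to these cells. This gains a factor $1/m$. Otherwise they concentrate near a hypersurface, which we straighten before starting again in lower dimension. Our cells are peak sets of holomorphic polynomials, and integration by parts replaces B\'ezout's theorem. The exponents obtained are effective, but we make no claim that they are sharp.

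Section \ref{prel} fixes the definitions. Section \ref{hyp} contains the two sides of the above alternative, and Section \ref{inc} the incidence estimate. Theorems A, B and D are proved in Section \ref{main}, and Theorem C in Section \ref{proj}.

\section{Preliminaries}\label{prel}

Positive means strongly positive, as in \cite{DS1}, and $dd^c=\frac i\pi\partial\bar\partial$. Throughout,
$$k=n-p,\qquad \ell=p-1,\qquad\text{so that}\quad k+\ell=n-1.$$
Thus $T$ has bidimension $(k,k)$. We write $\|S\|_E$ for the mass of a current $S$ on a set $E$, and $H_\eta$ for the open $\eta$-neighbourhood of a set $H$.

\subsection{Super-potentials}
Fix a smooth closed form $T_0$ cohomologous to $T$. If $R=dd^cU$, with $U$ a smooth real $(k,k)$-form, set
$$\mathcal U_T(R)=\langle T-T_0,U\rangle .$$
This does not depend on the choice of $U$. Let $\|R\|_*$ be the infimum of $\|R^+\|_X+\|R^-\|_X$ over decompositions $R=R^+-R^-$ into positive closed currents, and let $\|\cdot\|_{-2}$ be the norm dual to $\mathcal C^2$. The current $T$ has \emph{H\"older continuous super-potentials} if there are $C>0$ and $0<\alpha\le1$ such that
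\begin{equation}\label{H}
|\mathcal U_T(R)|\le C\|R\|_{-2}^\alpha\quad\text{whenever }\|R\|_*\le1 .
\end{equation}
The choice of $T_0$ is irrelevant; see \cite{DS2,DNV}.

We shall use the following kernel \cite{BGS,DS2,DNV}. Let $\Pi$ be the blow-up of $X\times X$ along the diagonal. On the blow-up there are smooth real $(n-1,n-1)$-forms $\gamma_1,\gamma_2$, and a function $\varphi$ with a logarithmic pole along the exceptional divisor, with this property: if $\mathcal K=\Pi_*(\varphi\gamma_1+\gamma_2)$ and $R$ is smooth and exact, then
\begin{equation}\label{ker}
U(y)=\int_{y'}\mathcal K(y,y')\wedge R(y')
\end{equation}
is a smooth solution of $dd^cU=R$.

\subsection{Two local conditions}
Let $D\subset\C^n$ be a bounded open set and let $T$ have finite mass on $D$. A \emph{chart of distortion $\lambda$} is an injective holomorphic map $\Psi:\B\to D$ with $\|d\Psi\|\le1$ and $\|(d\Psi)^{-1}\|\le\lambda$ everywhere. Write $z=(z',z'')\in\C^{k+1}\times\C^\ell$.

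\smallskip
\noindent{\bf Condition (P).} {\it There is $0<a\le1$ such that, for all small $\delta$ and all charts $\Psi$ of distortion $\delta^{-a}$,}
$$\int_{\B_{1/4}\cap\{|z'|<\delta\}}\Psi^*T\wedge(dd^c|z'|^2)^k\le\delta^{2k+a}.$$

For a compact set $K\subset D$ and a positive closed current $R$ of bidimension $(\ell,\ell)$ on $D$, we measure incidences at scale $t$ by
$$I_t(T,R;K)=\int_{y\in K,\ |y-y'|<t}T(y)\wedge R(y')\wedge\Omega_t^{n-1},$$
where $\Omega_t=dd^c\big(|y|^2+|y'|^2+t^{-2}|y-y'|^2\big)$.

\smallskip
\noindent{\bf Condition (I).} {\it There is $0<b\le1$ such that for every compact $K\subset D$ there are $C,t_0>0$ with}
$$I_t(T,R;K)\le Ct^b\|R\|_D\quad\text{\it for all $R$ and all }t<t_0 .$$

\subsection{Integration by parts}
The next lemma is a version of an inequality of B\l ocki \cite{Bl}. Its constant does not depend on the shape of $\{h\le0\}$, and this will be essential.

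\begin{lemma}\label{parts}
Let $S$ be a positive closed current of bidimension $(r,r)$ on a complex manifold. Let $h$ and $f$ be smooth psh functions such that $\{h\le0\}$ is compact and $\osc f\le L$. With $h_-=\max(-h,0)$,
$$\int h_-^{r+3}\,S\wedge(dd^cf)^r\le(r+3)!\,L^r\int h_-^3\,S\wedge(dd^ch)^r .$$
\end{lemma}

\begin{proof}
We may assume $-L\le f\le0$. For $j\ge4$ we have $dd^c(h_-^j)\ge-jh_-^{j-1}dd^ch$. So for a positive closed current $\Gamma$ of bidimension $(1,1)$,
$$\int h_-^j\,dd^cf\wedge\Gamma=\int f\,dd^c(h_-^j)\wedge\Gamma\le jL\int h_-^{j-1}dd^ch\wedge\Gamma .$$
Apply this $r$ times.
\end{proof}

\section{Measures and hypersurfaces}\label{hyp}

In this section we work in $\C^q$ with $q\ge1$. Hypersurfaces are algebraic, and constants depend only on $q$.

\subsection{Measures which avoid hypersurfaces}
We construct the cells from a balanced basis in the sense of \cite{BLY,Do}.

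\begin{lemma}\label{peak}
Let $m\ge2$ be an integer and $0<\eta<1/2$. Let $\tau$ be a probability measure on $\C^q$ with bounded density and compact support. Assume that $\tau(H_\eta)\le1/4$ for every hypersurface $H$ of degree at most $m$. Then there are a smooth psh function $\psi$ and polynomials $s_x$, depending continuously on $x\in\C^q$, such that the following hold with $\kappa_x=|s_x|^2e^{-\psi}$.
\begin{enumerate}
\item[(a)] $dd^c\psi\lesssim m\eta^{-2}\beta$, and $\osc\psi\lesssim m\log(1/\eta)$ on the unit ball.
\item[(b)] $\kappa_x\le1$ and $|\nabla\kappa_x|\lesssim m/\eta$.
\item[(c)] $\int\kappa_x(z)\,d\tau(x)\lesssim m^{-q}$ for every $z$.
\item[(d)] $\int\tau(\{\kappa_x\ge e^{-5}\})^{1/2}\,d\tau(x)\gtrsim m^{-q/2}(\log m)^{-q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi=(\xi_1,\dots,\xi_N)$ be a basis of the polynomials of degree at most $m$, so that $N\asymp m^q$. The integrals $\int\log|P|\,d\tau$ are bounded on the unit sphere of this space. Hence $A\mapsto\int\log|A\xi|\,d\tau$ attains a minimum on ${\rm SL}(N,\C)$. Change the basis so that it does so at the identity. The first variation gives
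\begin{equation}\label{bal}
\int\frac{|\langle\xi(x),v\rangle|^2}{|\xi(x)|^2}\,d\tau(x)=\frac{|v|^2}N,\qquad v\in\C^N .
\end{equation}
Put $w=\log|\xi|^2$. Let $\psi=w*\chi_\eta\ge w$, where $\chi_\eta$ is a standard radial mollifier supported in the ball of radius $\eta$. Set
$$s_x(z)=\langle\xi(z),\xi(x)\rangle/|\xi(x)|,\qquad c(x,z)=|s_x(z)|^2e^{-w(z)} .$$
Then $c$ is symmetric and $\kappa_x(z)\le c(x,z)\le1$, so \eqref{bal} gives (c).

The function $w/2m$ is in the Lelong class. Therefore the mean of $w$ on any ball differs from its supremum there by $O(m)$, and multiplying the radius by $A>1$ raises the supremum by at most $2m\log A$. This proves (a), and also $|\nabla\psi|\lesssim m/\eta$. Cauchy's estimate on balls of radius $\eta/m$ then gives $|\nabla s_x|\lesssim(m/\eta)e^{\psi/2}$, whence (b).

We claim that $E=\{\psi-w\le4\}$ has $\tau(E)\ge1/2$. Let $s=\sum g_i\xi_i$, with independent standard complex Gaussians $g_i$. At each point, $\log|s|^2-w$ has the law of $\log|g_1|^2$, whose second moment is less than $2$. So at each point
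$$Z=\big(\log|s|^2-w\big)-\big(\log|s|^2-w\big)*\chi_\eta$$
has second moment at most $8$. If $s$ has no zero within distance $\eta$ of $z$, the mean value property gives $Z(z)=\psi(z)-w(z)$. By the hypothesis and Fubini's theorem, this event has probability at least $1/2$ for all $z$ in a set of $\tau$-measure at least $1/2$. Such $z$ lie in $E$, and the claim follows.

We now use the tensor power argument of \cite{We}. For an integer $J\geq1$, the vectors $\xi(x)^{\otimes J}$ span a space of dimension at most $(mJ+1)^q$, since their coordinates are polynomials of degree at most $mJ$. Integrate the orthogonal projections onto these vectors over $E$. The resulting operator $A$ satisfies $({\rm tr}A)^2\le{\rm rank}(A)\,{\rm tr}(A^2)$, so
$$\iint_{E\times E}c(x,z)^J\,d\tau(x)\,d\tau(z)\ge\tfrac14(mJ+1)^{-q}.$$
Choose $J\asymp\log m$ so that $2^{-J}$ is at most half of the right hand side. The sets $E_x=\{z\in E:c(x,z)\ge1/2\}$ then satisfy
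$$\int\tau(E_x)\,d\tau(x)\gtrsim(m\log m)^{-q}.$$
On the other hand $\tau(E_x)\le2/N$ by \eqref{bal}, so $\tau(E_x)^{1/2}\ge(N/2)^{1/2}\tau(E_x)$. Since $\kappa_x\ge e^{-5}$ on $E_x$, we obtain (d).
\end{proof}

\subsection{Measures near a hypersurface}
Here we only need to find one graph that carries a fair share of the mass. Discriminants and hyperbolicity are used for much finer parametrizations in \cite{BN}; see also \cite{FY}.

\begin{lemma}\label{graph}
Let $0<\theta<1/8$, and let $\eta$ be small in terms of $q$ and $\theta$. Let $\tau$ be a probability measure on the unit ball of $\C^q$, carried by $H_\eta$ for a hypersurface $H$ of degree at most $m$. Then there exist a number $s\in[\eta,\eta^{\theta^{q-1}}]$, unitary coordinates $(u,v)\in\C^{q-1}\times\C$, a ball $B'\subset\C^{q-1}$ of radius comparable to $s^\theta$, and a holomorphic function $g$ on $2B'$ with $|g|\le C$, such that
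$$\tau\big(\{u\in B',\ |v-g(u)|\le Cs\}\big)\gtrsim m^{-C}s^{C\theta}.$$
\end{lemma}

\begin{proof}
If $q=1$, then $H$ has at most $m$ points and we take $s=\eta$. Let $q\ge2$, and argue by induction.

For $x\in H_\eta\setminus H$, the function
$$\vec v\mapsto-\log\inf\{|t|:x+t\vec v\in H\}$$
is psh and logarithmically homogeneous, because $\C^q\setminus H$ is pseudoconvex. Its maximum on the unit sphere is at least $\log(1/\eta)$, and its mean there differs from the maximum by $O(1)$. So for at least half of all directions, the complex line through $x$ meets $H$ within distance $C\eta$ of $x$. By Fubini's theorem, we can choose unitary coordinates $(u,v)$ such that the $v$-direction has this property on a set $A$ with $\tau(A)\ge1/4$. We can also arrange that a reduced equation $P$ of $H$ is monic of degree $\deg P$ in $v$.

For generic $v_1\in[3,4]$ and $v_2\in[5,6]$, the polynomial
$$Q(u)=P(u,v_1)\,P(u,v_2)\,{\rm disc}_vP(u,\cdot)$$
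is nonzero and has degree at most $3m^2$.

Suppose that half of the mass of $A$ projects into the $\eta^\theta$-neighbourhood of $\{Q=0\}$. Apply the induction hypothesis to the normalized projection of this part, with $\eta^\theta$ in place of $\eta$. Regard the resulting graph, over a ball $B'\subset\C^{q-2}$, as independent of $v$. Cover $B'\times\{|v|\le1\}$ by $O(s^{-2\theta})$ balls, centred in this set and with a quarter of the radius of $B'$. One of them gives the conclusion.

Otherwise there is a point $u_0$, at distance at least $\eta^\theta$ from $\{Q=0\}$, such that the part of $A$ over $B'=B(u_0,\eta^\theta/4)$ has mass $\gtrsim\eta^{2q\theta}$. Over $4B'$ the roots of $P(u,\cdot)$ are holomorphic functions omitting $v_1$ and $v_2$. One of them, say $g$, satisfies $|v-g(u)|\le C\eta$ on a fraction $1/m$ of that part. In particular $|g|\le2$ somewhere in $B'$, so $|g|\le C$ on $2B'$ by Schottky's theorem. Take $s=\eta$.
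\end{proof}

\section{The incidence estimate}\label{inc}

\begin{theorem}\label{PI}
Condition {\rm(P)} implies condition {\rm(I)}, with $b$ depending only on $n$ and $a$.
\end{theorem}

Fix $K$, and let $\|R\|_D\le1$. Let $\sigma$ be the image under $(y,y')\mapsto y$ of the measure
$$T(y)\wedge R(y')\wedge\Omega_t^{n-1}\quad\text{restricted to }\{y\in K,\ |y-y'|<t\}.$$
Its mass is $I_t(T,R;K)$. Put $r_0=1/100$ and $\nu=a/4n$.

For $0\le q\le n$, write the points of $\C^n$ as $(z,\zeta)\in\C^q\times\C^{n-q}$. We say that $\sigma$ is \emph{$(q,\e)$-concentrated at scale $\rho$} if there is a chart $\Psi$ of distortion $\rho^{-\e}$ such that
$$\sigma(\Psi(\mathcal N))\ge\rho^\e,\qquad \mathcal N=\{|z|<r_0,\ |\zeta|<\rho\}.$$
In that case we let $\tau_0$ be the probability measure on $\C^q$ obtained by restricting $\Psi^*\sigma$ to $\mathcal N$, projecting and normalizing. We also set
$$m=\lceil\rho^{-(2n+3)\e}\rceil,\qquad\eta=\rho^\nu .$$

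In the next two lemmas we assume $(2n+3)\e\le\nu$ and $t^{1/2}\le\rho\le t^c$ for a fixed $c>0$, and we take $t$ small. Neither the constants nor the threshold for $t$ depend on $R$.

\begin{lemma}\label{spread}
If $\sigma$ is $(q,\e)$-concentrated at scale $\rho$, then $q\ge1$ and $\tau_0(H_{2\eta})>1/4$ for some hypersurface $H\subset\C^q$ of degree at most $m$.
\end{lemma}

\begin{proof}
Suppose not. Let $\tau$ be the convolution of $\tau_0$ with the uniform probability measure on the ball of radius $\rho$. If $q\ge1$, Lemma \ref{peak} applies to $\tau$. If $q=0$, its conclusions hold trivially with $\psi=0$ and $\kappa_x=1$.

We pull everything back by $\Psi$ and keep the same notation. Then $\|T\|_\B\lesssim\rho^{-2k\e}$ and $\|R\|_\B\lesssim\rho^{-2\ell\e}$. Put $L=\log(1/t)$; any fixed power of $L$ is $O(\rho^{-\e})$. Define
$$\phi_x(z,\zeta)=-\log\kappa_x(z)+r_0^{-2}|z|^2+\rho^{-2}|\zeta|^2\ge0 .$$
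Outside $\{s_x=0\}$ this function is smooth and psh, and its Levi form
$$\Theta=dd^c\big(\psi+r_0^{-2}|z|^2+\rho^{-2}|\zeta|^2\big)$$
does not depend on $x$. The set $\{\phi_x\le25\}$ is compact, avoids $\{s_x=0\}$, and lies in
$$\mathcal N^*=\{|z|\le5r_0,\ |\zeta|\le5\rho\}\subset\B_{1/16}.$$
Let $\lambda_T$ and $\lambda_R$ be the restrictions to $\mathcal N^*$ of the measures $T\wedge\Theta^k$ and $R\wedge\Theta^\ell$, and write $|\lambda_T|$, $|\lambda_R|$ for their masses.

\smallskip
\emph{Step 1: incidences in one cell.} Consider a pair of points counted by $\sigma$. Assume that the first point lies in $\mathcal N$ and has its $z$-coordinate within $\rho$ of $\{\kappa_x\ge e^{-5}\}$. Such pairs have total mass at least $\rho^\e\,\tau(\{\kappa_x\ge e^{-5}\})$.

The second point also lies in the chart, at distance at most $\rho^{-\e}t\le\rho$ from the first. Since $\rho m/\eta$ is small, property (b) gives $\kappa_x\ge e^{-6}$ at both points. Hence $\phi_x\le6+2+4=12$ at both, and the function
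$$h(y,y')=\phi_x(y)+\phi_x(y')-25$$
is at most $-1$ on these pairs.

In the original coordinates, let $f=|y|^2+|y'|^2+\log(|y-y'|^2+t^2)$. This function is psh, has oscillation $O(L)$, and satisfies $\Omega_t\le4\,dd^cf$ where $|y-y'|<t$. Apply Lemma \ref{parts} to $h$, $f$ and $T\otimes R$. For reasons of bidegree, $(T\otimes R)\wedge(dd^ch)^{n-1}$ is a constant multiple of $(T\wedge\Theta^k)\otimes(R\wedge\Theta^\ell)$. As $\kappa_x\ge e^{-25}$ on $\{\phi_x\le25\}$, we get
$$\rho^\e\,\tau(\{\kappa_x\ge e^{-5}\})\lesssim L^{n-1}\int\kappa_x\,d\lambda_T\int\kappa_x\,d\lambda_R .$$

\smallskip
\emph{Step 2: summing over the cells.} Take square roots and integrate with respect to $d\tau(x)$. Use (d) on the left, and the Cauchy-Schwarz inequality and (c) on the right. This gives
\begin{equation}\label{cells}
\rho^\e m^q\lesssim L^{3n}\,|\lambda_T|\,|\lambda_R| .
\end{equation}

\smallskip
\emph{Step 3: the total masses.} On $\mathcal N^*$ we have $\rho^{-2}dd^c|\zeta|^2\lesssim dd^c\log(|\zeta|^2+\rho^2)$. The last potential has oscillation $O(L)$ on $\B$, and $\psi$ has oscillation $O(mL)$. The Chern-Levine-Nirenberg inequality yields
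\begin{equation}\label{massR}
|\lambda_R|\lesssim\rho^{-2\ell\e}L^\ell\,m^{p-1}.
\end{equation}

For $T$, we expand $\Theta^k$ and must estimate
$$M_j=\int_{\mathcal N^*}T\wedge\big(dd^c(\psi+|z|^2)\big)^j\wedge\big(\rho^{-2}dd^c|\zeta|^2\big)^{k-j},$$
where $0\le j\le\min(k,q)$ and $k-j\le n-q$. If $k-j=n-q$, then $j=q-p$, and the same inequality gives $M_j\lesssim\rho^{-2k\e}L^km^{q-p}$.

If $k-j<n-q$, we use condition (P). By (a), $M_j$ is bounded by a constant times $(m\eta^{-2})^j\rho^{-2(k-j)}$ times a sum of integrals
$$\int_{\mathcal N^*}T\wedge\bigwedge_{i\in I}dd^c|z_i|^2\wedge\bigwedge_{i\in J}dd^c|\zeta_i|^2,\qquad|I|=j,\quad|J|=k-j .$$
There is an unused coordinate $\zeta_{i_0}$, with $i_0\notin J$. Cover the range of $z_I$ by $O(\rho^{-2j})$ balls of radius $\rho$ centred in that range. Let $o\in\B_{1/16}$ have one of these centres as its $z_I$-coordinates, and all other coordinates zero. Apply (P), with $\delta=12\rho$, to the chart $\Psi(o+\frac12\,\cdot\,)$, ordering the variables so that $(z_I,\zeta_J,\zeta_{i_0})$ play the role of $z'$. The part of the integral over the corresponding ball is $O(\rho^{2k+a})$. Therefore, by the choice of $\nu$,
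$$M_j\lesssim(m\eta^{-2})^n\rho^a\lesssim m^{-n}\le m^{q-p}.$$
Combining the two cases,
\begin{equation}\label{massT}
|\lambda_T|\lesssim\rho^{-2k\e}L^k\,m^{q-p}.
\end{equation}

The powers of $m$ in \eqref{massR} and \eqref{massT} add up to $q-1$. So \eqref{cells} gives $m\lesssim\rho^{-(2n+2)\e}$, which contradicts the definition of $m$ when $t$ is small.
\end{proof}

\begin{lemma}\label{descent}
For every $\e'>0$ there are $\e,c'>0$, depending only on $n,a,\e'$, with the following property. If $\sigma$ is $(q,\e)$-concentrated at scale $\rho$, then it is $(q-1,\e')$-concentrated at some scale $\rho'\in[\rho,\rho^{c'}]$.
\end{lemma}

\begin{proof}
Take $H$ from Lemma \ref{spread}. Apply Lemma \ref{graph} to the normalized restriction of $\tau_0$ to $H_{2\eta}$, with a parameter $\theta$ to be chosen. We obtain $s$, $(u,v)$, $B'$ and $g$, with
$$\rho\le s\le(2\rho^\nu)^{\theta^{n-1}} .$$
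Put $r=s^{2\theta}$. Subdividing $B'$, we find $u_1\in B'$ such that
$$\tau_0\big(\{|u-u_1|<r_0r,\ |v-g(u)|\le Cs\}\big)\gtrsim m^{-C}s^{C\theta},$$
where $C$ depends only on $n$. Define
$$\Xi(u,v)=\big(u_1+ru,\ g(u_1+ru)+rv\big),\qquad\Psi'(u,v,\zeta)=\Psi\big(\Xi(u,v),\zeta/2\big).$$
By Cauchy's estimate $|\nabla g|\lesssim s^{-\theta}$ on $\frac32B'$. Hence $\|d\Xi\|\lesssim s^\theta$ and $\|(d\Xi)^{-1}\|\lesssim s^{-3\theta}$ on the unit ball. The image of this ball is small and meets $\{|z|<r_0\}$. So $\Psi'$ is a chart, of distortion $O(\rho^{-\e}s^{-3\theta})$.

In the new chart, the part of $\sigma$ just selected lies in
$$\{|u|<r_0,\ |v|\le Cs^{1-2\theta},\ |\zeta|<2\rho\}\subset\{|u|<r_0,\ |(v,\zeta)|<\rho'\},$$
where $\rho'=s^{1/2}$. Its mass is $\gtrsim\rho^\e m^{-C}s^{C\theta}$. Choose first $\theta$ small in terms of $n$ and $\e'$. Then choose $\e$ so small that $\rho^\e m^{-C}\ge s^\theta$, which the upper bound for $s$ allows. The mass is now at least $(\rho')^{\e'}$ and the distortion at most $(\rho')^{-\e'}$.
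\end{proof}

\begin{proof}[Proof of Theorem \ref{PI}]
Let $\e_0=\nu/(2n+3)$. For $q=1,\dots,n$, let $\e_q\le\e_0$ be given by Lemma \ref{descent} with $\e'=\e_{q-1}$. Cover $K$ by a fixed number $C$ of sets $\Psi(\B_{r_0})$, where the $\Psi$ are affine charts.

If $I_t(T,R;K)\ge Ct^{\e_n/2}$ with $t$ small, then $\sigma$ is $(n,\e_n)$-concentrated at scale $t^{1/2}$. After $n$ applications of Lemma \ref{descent}, it is $(0,\e_0)$-concentrated at a scale between $t^{1/2}$ and a fixed power of $t$. This contradicts Lemma \ref{spread}. So (I) holds with $b=\e_n/2$.
\end{proof}

\section{Proofs of Theorems A, B and D}\label{main}

\subsection{Frostman currents have H\"older super-potentials}\label{suff}
Assume \eqref{F} on $D$. Given a chart $\Psi$, put $\Phi(z)=\Psi(4\delta z',z'')$. Since $z''$ has only $p-1$ components,
$$\Phi^*\beta^p\le\big(16\delta^2dd^c|z'|^2+dd^c|z''|^2\big)^p\lesssim\delta^2\beta^p .$$
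By \eqref{F}, the integral in (P) is $O(\delta^{2k+2a})$. Thus (P) holds near every point of $X$, and so does (I) by Theorem \ref{PI}.

It remains to pass from (I) to \eqref{H}. We cut off the kernel as in \cite{DNV}. Let $R=R^+-R^-$ be smooth and exact, with $\|R^\pm\|_X\le2$, and let $U$ be given by \eqref{ker}. For small $\delta$, a partition of unity gives, off the diagonal,
$$\mathcal K=\mathcal K'+\sum_{t=2^{-j}\delta,\ j\ge0}\mathcal K_t .$$
Here $\mathcal K'$ is smooth with $\mathcal C^2$ norm $O(\delta^{-C})$, and $\mathcal K_t$ is smooth and supported where $\dist(y,y')\asymp t$. The corresponding series for $U$ converges uniformly, because $R$ is smooth and the coefficients of $\mathcal K$ are $O(\dist^{2-2n}|\log\dist|)$.

On the support of $\mathcal K_t$, a K\"ahler form on the blow-up is $\lesssim\Omega_t$ in local coordinates. So $\pm\mathcal K_t\lesssim|\log t|\,\Omega_t^{n-1}$, and (I) gives
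$$|\langle T\otimes R^\pm,\mathcal K_t\rangle|\lesssim t^b|\log t| .$$
The same bound is immediate for the smooth form $T_0$ in place of $T$. Hence
$$|\mathcal U_T(R)|\lesssim\delta^{-C}\|R\|_{-2}+\delta^{b/2},$$
and optimizing in $\delta$ gives \eqref{H}.

\subsection{The converse}
Assume \eqref{H}, and let $D$ be a relatively compact coordinate ball. We first prove (P).

Let $\Psi$ be a chart of distortion $\lambda$, and put $L=\log(1/\delta)$. For $t\in\{\delta,2\delta\}$, let $w_t$ be a regularized maximum of
$$\log(|z'|^2+t^2)\qquad\text{and}\qquad20L\big(|z|^2-\tfrac14\big).$$
It equals the first function on $\B_{1/4}$ and the second outside $\B_{2/3}$. Multiply $w_t$ by a fixed cut-off function, supported in $\B$ and equal to $1$ on $\B_{3/4}$, and transport the product to $X$ by $\Psi$. We obtain smooth functions $v_t$ with
$$\Theta_t:=CL\lambda^2\omega+dd^cv_t\ge0 .$$
Set $U=(v_{2\delta}-v_\delta)\Theta_\delta^k\ge0$. Then $R=dd^cU=(\Theta_{2\delta}-\Theta_\delta)\wedge\Theta_\delta^k$ satisfies $\|R\|_*\lesssim(L\lambda^2)^{k+1}$. In the chart,
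$$0\le v_{2\delta}-v_\delta\le\frac{3\delta^2}{|z'|^2+\delta^2},\qquad\Theta_\delta\lesssim\frac{L^2\lambda^2}{|z'|^2+\delta^2}\,\beta .$$
As $z'\in\C^{k+1}$, integration gives $\|R\|_{-2}\lesssim\|U\|_X\lesssim(L\lambda)^{2k+1}\delta^2$. By \eqref{H} and homogeneity,
$$\langle T,U\rangle=\langle T_0,U\rangle+\mathcal U_T(R)\lesssim(L\lambda)^{C}\delta^{2\alpha}.$$
On $\B_{1/4}\cap\{|z'|<\delta\}$ we have $U\gtrsim\delta^{-2k}(dd^c|z'|^2)^k$. So (P) holds if $a$ is small enough, and Theorem \ref{PI} gives (I).

To reach maps of arbitrary distortion we regularize $T$. Choose a smooth radial psh function $\phi\ge\log|z|$ on $\C^n$, with equality for $|z|\ge1$, and put $\phi_t(z)=\phi(z/t)+\log t$. Let $T^t$ be the average of the translates of $T$ with respect to the probability measure $(dd^c\phi_t)^n$. On compact subsets of $D$, the $\mathcal C^j$ norm of $T^t$ is $O(t^{-2n-j})$.

\begin{lemma}\label{dyadic}
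Assume {\rm(I)}. Let $U$ be a real current of bidimension $(p,p)$, supported in a fixed compact subset of $D$. If $-R\le dd^cU\le R$ for a positive closed current $R$ on $D$, then for small $t$
$$|\langle T^{t/2}-T^t,U\rangle|\lesssim t^b\|R\|_D .$$
\end{lemma}

\begin{proof}
We have $(dd^c\phi_t)^n-(dd^c\phi_{t/2})^n=dd^c\Gamma_t$, where
$$\Gamma_t=(\phi_t-\phi_{t/2})\sum_{j=0}^{n-1}(dd^c\phi_t)^j\wedge(dd^c\phi_{t/2})^{n-1-j}.$$
This form is smooth, vanishes for $|z|\ge t$, and satisfies $0\le\Gamma_t\lesssim(t^{-2}\beta)^{n-1}$. Up to sign, the quantity to be estimated is
$$\int\Gamma_t(y-y')\wedge T(y)\wedge dd^cU(y').$$
Its modulus is $O(I_t(T,R;K))$ for a slightly larger compact set $K$.
\end{proof}

Let now $D'\Subset D$ be a ball, and let $\Phi:\B\to D'$ be holomorphic and injective. Fix a cut-off function $\chi\ge0$, supported in $\B_{3/4}$ and equal to $1$ on $\B_{1/2}$, and put
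$$A(t,\Phi)=\int\chi\,\Phi^*T^t\wedge\beta^k .$$
A Taylor polynomial $P$ of $\Phi$, of degree $d\lesssim\log(1/t)$, is within $t^{2n+2}$ of $\Phi$ in $\mathcal C^1(\B_{3/4})$. Replacing $\Phi$ by $P$ changes $A(t,\Phi)$ and $A(t/2,\Phi)$ by $O(t)$.

View $P$ as a rational self-map of $\P^n$. The direct image $P_*(\omega_{FS}^{k+1})$, taken through the graph, is positive and closed, and has mass at most $d^\ell$. A fixed multiple of it dominates $\pm dd^cP_*(\chi\beta^k)$. Lemma \ref{dyadic} therefore gives
$$|A(t/2,\Phi)-A(t,\Phi)|\lesssim t+d^\ell t^b\lesssim t^{b/2}.$$
Sum over dyadic scales and use $T^t\lesssim t^{-2n}\beta^p$. For all small $t$,
$$\int_{\B_{1/2}}\Phi^*T\wedge\beta^k\lesssim t^{-2n}\int_{\B_{3/4}}\Phi^*\beta^p\wedge\beta^k+t^{b/2}.$$
The last integral is bounded independently of $\Phi$, by Cauchy's estimates. Optimizing in $t$ gives \eqref{F} on $D'$. This completes the proof of Theorem A. \qed

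\medskip
Theorem B is the case $p=n$, combined with the theorem of Dinh and Nguy\^en quoted in the introduction.

\subsection{Proof of Theorem D}
The first paragraph of Subsection \ref{suff} is local, so (I) holds on a coordinate ball $D$ about any point. It also holds on every smaller ball, since (P) is inherited. Let $S$ be positive and closed of bidimension $(s,s)$, with $s\ge p$, and let $\chi$ be a real test form of bidegree $(s-p,s-p)$. Then
$$\pm dd^c(\chi\wedge S)\lesssim\|\chi\|_{\mathcal C^2}\,\beta^{s-p+1}\wedge S .$$
By Lemma \ref{dyadic}, the positive closed currents $T^t\wedge S$ converge as $t=2^{-j}\to0$, with error $O(t^b\|S\|_D\|\chi\|_{\mathcal C^2})$. Call the limit $T\wedge S$. It is the usual product when $S$ is smooth. If $S$ and $S'$ have bounded mass and $\|\chi\|_{\mathcal C^2}\le1$, with support in a fixed compact set, then
$$|\langle T\wedge S-T\wedge S',\chi\rangle|\lesssim t^{-2n-2}\|S-S'\|_{-2}+t^b .$$
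This gives H\"older continuity. Locally every $S$ is a limit of smooth positive closed forms. So the extension is unique, and the local definitions agree on overlaps. \qed

\section{The case of projective space}\label{proj}

Since $G$ acts transitively, $V_\vartheta=\int g_*[V]\,\vartheta(dg)$ is a smooth form for every smooth compactly supported measure $\vartheta$ on $G$. The distribution $h_V$ is defined by $\langle h_V,\vartheta\rangle=\langle W,V_\vartheta\rangle$.

\begin{proof}[Proof of Theorem C]
Assume \eqref{H}. Let $\vartheta$ be a smooth probability measure supported near $G_0$, and let $g$ be near the identity. The form $R=g_*V_\vartheta-V_\vartheta$ satisfies
$$\|R\|_*\lesssim\deg V,\qquad\|R\|_{-2}\lesssim\deg V\cdot\dist(g,{\rm id}),$$
and $\langle W,R\rangle=\mathcal U_T(R)$. As $\vartheta$ is arbitrary, $h_V$ is an $\alpha$-H\"older function with seminorm $O(\deg V)$.

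For the converse we may assume $a\le1$. By Theorem \ref{PI} and Subsection \ref{suff}, it suffices to prove (P) on a ball $D$ in an affine chart.

\smallskip
\emph{Step 1: polynomial graphs.} Take affine unitary coordinates $(x',x'')\in\C^{k+1}\times\C^\ell$ centred in $D$. Let $Q:\C^\ell\to\C^{k+1}$ be a polynomial map of degree at most $d$, and put $F=x'-Q(x'')$. The closure $V$ of $\{F=0\}$ has degree at most $d^\ell$.

Average the pull-backs of $T$, $W$ and $\omega^p$ against an approximate identity on $G$. We get smooth forms with $T_j=\Sigma_j+dd^cW_j$, $0\le\Sigma_j\lesssim\omega^p$ and $T_j\to T$. The functions
$$H_j(c)=\int_{V+(c,0)}W_j,\qquad c\in\C^{k+1},$$
are averages of translates of $h_V$. So they are $a$-H\"older near $0$, with seminorms bounded in terms of $d$. Integration along the fibres of $V\times\C^{k+1}\to\C^{k+1}$ gives
$$dd^cH_j=F_*T_j-F_*\Sigma_j .$$
Since translations act smoothly on $\P^n$, we have $F_*\Sigma_j\lesssim\deg V\,dd^c|c|^2$ near $0$. Test this identity against $\chi(c/\delta)(dd^c|c|^2)^k$, where $\chi$ is a cut-off function, and let $j\to\infty$. We obtain
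\begin{equation}\label{alg}
\int_{D\cap\{|F|<\delta\}}T\wedge(dd^c|F|^2)^k\le C'_d\,\delta^{2k+a}.
\end{equation}

Now apply \eqref{alg} to $F-\delta Mx''$, with $C\delta$ in place of $\delta$. Average over matrices $M$ with independent entries, uniformly distributed in the unit disc. The mean of $(dd^c|F-\delta Mx''|^2)^k$ is
$$k!\sum_{|J|=k}\ \bigwedge_{i\in J}\Big(dd^c|F_i|^2+\tfrac12\delta^2dd^c|x''|^2\Big)\gtrsim\big(dd^c|F|^2+\delta^2dd^c|x''|^2\big)^k .$$
Therefore
\begin{equation}\label{alg2}
\int_{D\cap\{|F|<\delta\}}T\wedge\big(dd^c|F|^2+\delta^2dd^c|x''|^2\big)^k\le C''_d\,\delta^{2k+a}.
\end{equation}

\smallskip
\emph{Step 2: arbitrary charts.} Let $a'=a/(12n)$, and let $\Psi$ be a chart of distortion $\lambda=\delta^{-a'}$. Put $F_0=z'\circ\Psi^{-1}$. Take $x_0\in\Psi(\B_{1/4}\cap\{z'=0\})$, and unitary coordinates centred at $x_0$ in which $\ker dF_0(x_0)=\{x'=0\}$.

The map $F_0$ is holomorphic on $B(x_0,1/2\lambda)$, with $\|dF_0\|\le\lambda$, and $\partial F_0/\partial x'$ has an inverse of norm at most $1$ at $x_0$. By Cauchy's estimates and the implicit function theorem, on a ball of radius $r\asymp\lambda^{-2}$ we can write $F_0=A(x)\big(x'-g(x'')\big)$, with
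$$\|dg\|\le1,\qquad\|A^{-1}\|\le2,\qquad\|A\|+\|dA\|\lesssim\lambda^2 .$$
Let $Q$ be the Taylor polynomial of $g$ of degree $d=\lceil2/a'\rceil$, and let $F=x'-Q(x'')$. On the ball of radius $s=r/\lambda$, the map $Q$ is within $\delta$ of $g$ in $\mathcal C^1$ norm. So on $B(x_0,s)\cap\{|F_0|<\delta\}$,
$$|F|<3\delta,\qquad dd^c|F_0|^2\lesssim\lambda^4\big(dd^c|F|^2+\delta^2dd^c|x''|^2\big).$$
The set $\Psi(\B_{1/4}\cap\{|z'|<\delta\})$ is covered by $O(\lambda^{6n})$ such balls. By \eqref{alg2}, the integral in (P) is $O(\lambda^{10n}\delta^{2k+a})$, because $d$ is fixed. This is at most $\delta^{2k+a'}$ for small $\delta$. So (P) holds with exponent $a'$.
\end{proof}

\end{document}
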